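\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\rP{{\rm P}}
\def\rE{{\rm E}}
\def\rD{{\rm D}}
\def\rS{{\rm S}}
\def\rd{{\rm d}}
\def\cW{\mathcal{W}}
\def\fh{\mathfrak{h}}
\def\1{{\bf 1}}

\begin{document}

\title{\bf Bulk Universality and Level Repulsion\\
for Noncolliding Gaussian Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The local statistics of noncolliding diffusions are computed from
harmonic transforms and determinants, and both tools rest on the Markov
property. We study noncolliding systems without this property.
We condition $N$ independent copies of a stationary Gaussian process,
whose spectral density decays like $|\lambda|^{-2H-1}$, not to collide
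during a long time. After a time change this covers fractional and
integrated Brownian motions. We prove that, around almost every point
of the bulk, the process of gaps converges to a limit which depends only
on $H$. For $H=1/2$ the limit is given by the extended sine kernel,
even if the particles have memory. For $0<H<1$ a gap of the limit is
smaller than $y$ with probability of order $y^{1+1/H}$, so that the
Dyson index is $\beta=1/H$.
\end{abstract}

\section{Introduction}

Noncolliding Brownian motion is solvable for two reasons.
It is the Doob transform of Brownian motion killed at the walls of the
Weyl chamber \cite{Dys62,Gra99}, and its correlation functions in
space and time are determinants \cite{NF98,KT10}.
Katori \cite{Kat14} derived the second property from the first by
writing the harmonic function as a determinant of martingales.
On the circle he used the resulting kernel to show relaxation to an
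equilibrium, whose infinite-volume limit has the extended sine kernel.
This line of argument starts from the exchange of two paths at their
first meeting \cite{KM59}, which needs the Markov property.
It therefore does not tell us whether the sine statistics and the
value $\beta=2$ come from the condition of noncollision or from the
solvability of the model.

In this paper we answer that question for a wide class of Gaussian
processes. Noncollision produces a universal local limit without any
Markov property. The limit is selected by the roughness of the paths,
and Dyson's model belongs to one member of a one-parameter family of
universality classes.

Let $H>0$, and let $X(t), t\in\R$ be a continuous centered stationary
Gaussian process with
$$
\rE[X(s)X(t)]=\frac{1}{2\pi}\int_\R e^{\sqrt{-1}\lambda(t-s)}f(\lambda)\,d\lambda .
$$
We make one assumption.
\begin{description}
\item[(A)] The function $f$ is even, continuous and strictly positive, and
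$|\lambda|^{2H+1}f(\lambda)\to1$ as $|\lambda|\to\infty$.
\end{description}
Put $\sigma^2=f(0)$. Let $\rP$ be the law of $N$ independent copies
$X_1,\dots,X_N$, and let $G_i=X_{i+1}-X_i$ be their gaps.
The noncolliding system is
$$
\P_{N,T}=\rP(\,\cdot\,|\,\cW),\qquad
\cW=\{G_i(t)\ge0 \mbox{ for } 1\le i<N,\ 0\le t\le T\}.
$$
Strict inequalities give the same law, because $\min_{[0,T]}G_i$ has no
atom \cite{Ylv68}.
Limits are taken along an arbitrary sequence with $N\to\infty$ and
$T\to\infty$. No relation between $N$ and $T$ is required.

The microscopic units of length and time, and the number of
microscopic cells in the system, are
\begin{equation}\label{eqn:units}
\delta=N^{-2H/(2H+1)},\qquad \tau=\delta^{1/H}=(N\delta)^{-2},\qquad V=NT/\tau .
\end{equation}
A constant $e_H\in(0,\infty)$ depending only on $H$ will be defined in
(\ref{eqn:eH}). Let
\begin{equation}\label{eqn:rho}
\rho(x)=\left(\frac{x_0^2-x^2}{2\sigma^2e_H(1+1/H)}\right)^{H},
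\qquad |x|\le x_0,
\end{equation}
where $x_0$ is fixed by $\int\rho=1$, and let $q:[0,1]\to[-x_0,x_0]$ be the
quantile function of $\rho$. Set $\delta_i=\delta q'(i/N)$ and
$\tau_i=\delta_i^{1/H}$. The \emph{local gap process} at label $i$ and
time $t$ is
$$
G^{i,t}_j(s)=\delta_i^{-1}G_{i+j}(t+\tau_i s).
$$
For $r\in\N$ and two processes indexed by $(j,s)$, let $\rd_r$ be the
$L^1$-Wasserstein distance between their laws for the norm
$\max_{|j|\le r}\sup_{|s|\le r}|\cdot|$. We write $G^{i,t}[Q]$ for the local gap
process under a law $Q$. For $\alpha\in(0,1/2)$, the average over the
bulk is denoted by
$$
\langle F\rangle_\alpha=\frac1{NT}\sum_{\alpha N\le i\le(1-\alpha)N}\int_1^{T-1}F(i,t)\,dt .
$$
Relative entropy is denoted by $\rD(\cdot|\cdot)$.

\begin{df}
A sequence of laws $Q=Q_{N,T}$ of $(X_1,\dots,X_N)$ is admissible if
$\rD(Q|\P_{N,T})=o(V)$.
\end{df}

The sequence $\P_{N,T}$ is itself admissible. Since $NT=o(V)$, it remains
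admissible when each path is reweighted by a factor between $e^{-CT}$
and $e^{CT}$. The following is our main theorem.

\begin{thm}\label{thm:main}
For every $H>0$ there is a process
$\Gamma^H=(\Gamma^H_j(s))_{j\in\Z,\,s\in\R}$ with continuous nonnegative
paths, stationary in $j$ and $s$ and of mean one, such that
$$
\big\langle\,\rd_r(G^{i,t}[Q],\Gamma^H)\,\big\rangle_\alpha\longrightarrow0
$$
for every $f$ satisfying {\rm(A)}, every admissible $Q$, every $r\in\N$
and every $\alpha\in(0,1/2)$.
\end{thm}

Thus the local law converges at all but a vanishing fraction of labels
and times. We do not prove convergence at a prescribed label.
In a $\beta$-ensemble a normalized gap is smaller than $y$ with
probability of order $y^{1+\beta}$. The next theorem finds the
corresponding exponent for $\Gamma^H$.

\begin{thm}\label{thm:repulsion}
Let $F_H(y)={\rm Prob}(\Gamma^H_0(0)<y)$. There are constants $c,C>0$
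depending on $H$ such that, for all small $y>0$,
\begin{align*}
F_H(y)&\le C\,y^{1+1/H} &&\mbox{if } H>0,\\
F_H(y)&\ge c\,y^{1+1/H} &&\mbox{if } 0<H<1,\\
F_H(y)&\ge c\,y^{1+1/H}\,|\log y|^{-1/(2H)} &&\mbox{if } 1\le H<2 .
\end{align*}
If $H<2$, then almost surely $\Gamma_j^H(s)>0$ for all $j$ and $s$.
\end{thm}

For $0<H<2$ the Dyson index is therefore $\beta=1/H$, and these
universality classes are all distinct. The class $H=1/2$ is the classical
one. Recall the extended sine kernel of density one,
$$
{\bf K}_{\sin}(s,x;t,y)=
\begin{cases}
\ \ \int_0^1e^{\pi^2v^2(t-s)/2}\cos(\pi v(y-x))\,dv, & s\le t,\\[1mm]
-\int_1^\infty e^{\pi^2v^2(t-s)/2}\cos(\pi v(y-x))\,dv, & s>t .
\end{cases}
$$

\begin{thm}\label{thm:sine}
We have $e_{1/2}=\pi^2/6$. The process $\Gamma^{1/2}$ is the gap process
of the determinantal process with kernel ${\bf K}_{\sin}$, taken under the
Palm measure in which the particle with label $0$ is at the origin at time $0$.
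\end{thm}

We give three examples.
\begin{description}
\item[Process 1:] \emph{Fractional Brownian motions.}
If $B$ has Hurst index $H\in(0,1)$, then $e^{-Ht}B(e^t)$ is stationary, and
its spectral density is a constant multiple of
$|\Gamma(1-H+\sqrt{-1}\lambda)|^2|\Gamma(\frac12+\sqrt{-1}\lambda)|^{-2}(H^2+\lambda^2)^{-1}$
\cite{NP00}. After normalization (A) holds. The transformation
preserves order, so the theorems describe $N$ fractional Brownian motions
conditioned not to collide during $[1,e^T]$. Every $\beta>1$ occurs.
\item[Process 2:] \emph{Integrated Brownian motions.}
These are the vicious accelerating walkers of \cite{XS11}.
The same transformation gives
$f(\lambda)=(\frac14+\lambda^2)^{-1}(\frac94+\lambda^2)^{-1}$. Here $H=3/2$ and
$\beta=2/3$.
\item[Process 3:] \emph{Locally Brownian particles with memory.}
For instance, $f(\lambda)=\frac12(1+\lambda^2)^{-1}+\frac12(4+\lambda^2)^{-1}$
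defines a process which is not Markov. The Karlin--McGregor formula does not
apply, but the local limit is determinantal.
\end{description}

Universality of the sine kernel, or of its discrete version, is known
for noncolliding Brownian motions and random walks from general initial data
\cite{Joh01,GP19}, for Brownian bridges with smooth boundary data
\cite{AH23}, and for static systems in which quadratic repulsion is built
into the density \cite{GV14}. These proofs use determinantal formulas
or a comparison with a model that has them. I know of no earlier local limit
theorem for noncolliding processes with memory, and for $H\ne1/2$ no
solvable model is available for comparison.

We show instead that all laws on $\cW$ of nearly minimal entropy have
nearly the same local statistics. This strategy is known for random surfaces
\cite{She05} and for log-gases \cite{LS17}, where optimal transport gives
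uniqueness of the minimizer \cite{EHL21}. In our problem transport
controls a gap only up to a slowly varying function, which may be much
larger than the gap itself. We remove this ambiguity by proving that every gap comes
close to zero at regular intervals. Laws of nearly minimal entropy are
glued from finite blocks by the non-symmetric Gaussian correlation
inequality of Nakamura and Tsuji \cite{NT25}.
For $H<1$ the value $\beta=1/H$ can be guessed from Molchan's two-sided
persistence exponent \cite{Mol99}, although our proof does not use it.

Section \ref{sec:pre} collects Gaussian inequalities and defines $e_H$.
Theorem \ref{thm:main} is proved in Section \ref{sec:main},
Theorem \ref{thm:repulsion} in Section \ref{sec:rep}, and
Theorem \ref{thm:sine} in Section \ref{sec:sine}.
Unless indicated otherwise, constants $c,C$ depend only on $H,f,r,\alpha$.

\section{Preliminaries}\label{sec:pre}

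\subsection{Gaussian measures on convex sets}

In this subsection $\rP$ is the law of any centered Gaussian family whose
Gaussian Hilbert space $\fh$ is separable, and $\|\xi\|^2=\rE\xi^2$.
An element $\zeta\in\fh$ acts on samples by the Cameron--Martin translation,
which adds $\rE[\xi\zeta]$ to each $\xi\in\fh$. If $\mu^\zeta$ is the translate of
a law $\mu$, then
\begin{equation}\label{eqn:CM}
\rD(\mu^\zeta|\rP)=\rD(\mu|\rP)+\rE_\mu\zeta+\tfrac12\|\zeta\|^2 .
\end{equation}
We call $\mu$ \emph{centered} if $\rE_\mu\xi=0$ for all $\xi\in\fh$.
A law $\mu$ of finite entropy is a translate of a centered law $\mu^\circ$,
and (\ref{eqn:CM}) gives
\begin{equation}\label{eqn:center}
\rD(\mu|\rP)\ge\rD(\mu^\circ|\rP)+\rE_\mu\xi-\tfrac12\|\xi\|^2,\qquad\xi\in\fh .
\end{equation}
A \emph{convex perturbation} of $\rP$ is a probability law with density
proportional to $\1_Ae^\xi$, where $\xi\in\fh$ and $A$ is a countable
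intersection of half-spaces $\{\xi_l\ge c_l\}$ with $\xi_l\in\fh$.
The law $\P_{N,T}$ is an example.

\begin{lem}\label{lem:gauss}
Let $\nu$ be a convex perturbation of $\rP$.
\begin{description}
\item[(i)] Any law $\mu$ with $\rD(\mu|\nu)<\infty$ can be coupled with $\nu$ so that the
samples differ by a random translation $\zeta$ with $\rE\|\zeta\|^2\le2\rD(\mu|\nu)$.
\item[(ii)] $\nu(|\xi-\rE_\nu\xi|>z)\le2\exp(-z^2/2\|\xi\|^2)$ for $\xi\in\fh$ and $z>0$.
\item[(iii)] If $\nu$ is centered and $K$ is a countable intersection of slabs
$\{|\xi_l|\le c_l\}$, then $\nu(K)\ge\rP(K)$.
\end{description}
\end{lem}

\begin{proof}
By Pr\'ekopa's theorem \cite{Pre73}, each finite-dimensional marginal of $\nu$ has
a log-concave density with respect to the standard Gaussian measure
$\gamma$. For such measures (i) is Talagrand's inequality in the form of
\cite{OV00}, and (ii) is Gaussian concentration \cite{Led01}.
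To get (i) in general, couple the first $n$ coordinates in an orthonormal basis of $\fh$
and take a weak limit. The cost is lower semicontinuous.

For (iii) we may work in $\R^n$, with $K$ closed, convex and symmetric. We use
\cite[Theorem 1.1]{NT25}: if two convex sets have the same barycenter
with respect to $\gamma$, then $\gamma(K_1\cap K_2)\ge\gamma(K_1)\gamma(K_2)$.
It suffices to treat the contractions of $\nu$ by factors less than one. So we may
assume $d\nu\propto\phi\,d\gamma$ with $\phi\le1$ log-concave and Lebesgue integrable.
Consider the convex set
$$
\{(x,y)\in\R^n\times\R^m:\ |y|\le\varrho\,(1+m^{-1}\log\phi(x))\}.
$$
The Gaussian measure of its section at $x$, multiplied by a constant, converges
in $L^1(dx)$ to $(1+m^{-1}\log\phi)_+^m$ as $\varrho\to0$. This function
converges to $\phi$ as $m\to\infty$. We obtain convex sets $A_l$ whose
normalized section functions $\phi_l$ tend to $\phi$ in $L^1$.

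Let $a_l$ maximize $\phi_l*\gamma$. Then $A_l-(a_l,0)$ has barycenter zero.
The function $\phi*\gamma$ is log-concave and analytic and vanishes at infinity,
so it has a unique maximizer. This is the origin, because $\nu$ is centered.
Hence $a_l\to0$. Apply the cited inequality to $A_l-(a_l,0)$ and
$K\times\R^m$, and let $l\to\infty$.
\end{proof}

Part (iii) contains Royen's inequality $\rP(K\cap K')\ge\rP(K)\rP(K')$ for two such
sets \cite{Roy14}.

\subsection{Small balls and polynomial approximation}

The Cameron--Martin norm of a stationary process with spectral density $g$ is
$\|k\|_g^2=(2\pi)^{-1}\int|\widehat k|^2/g$. Put
$f_{H,b}(\lambda)=(b^2+\lambda^2)^{-H-1/2}$.

\begin{lem}\label{lem:ball}
If a centered stationary Gaussian process $Z$ has spectral density at most $Af_{H,b}$, then for
$L\ge1/b$ and $\eta>0$,
$$
-\log\rP\Big(\sup_{[0,L]}|Z|\le\eta\Big)\le C_H\,L\,(\sqrt A/\eta)^{1/H}.
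$$
\end{lem}

\begin{proof}
The Mat\'ern process $M$ with density $f_{H,1}$ satisfies
$-\log\rP(\sup_{[0,1]}|M|\le x)\le Cx^{-1/H}$. For small $x$ this is
\cite[Lemma 3]{VZ11}, and for large $x$ it follows from the Gaussian tail of the
supremum. By Anderson's inequality we may replace $Z(t)$ by
$\sqrt A\,b^{-H}M(bt)$. Cover $[0,bL]$ by at most $2bL$ unit intervals and use
Royen's inequality.
\end{proof}

We will use the Sobolev embedding in the localized form
\begin{equation}\label{eqn:sob}
\sum_{l\in\Z}\sup_{[l,l+1]}|k|^2\le C\int(1+\lambda^2)^{H+1/2}|\widehat k|^2d\lambda .
\end{equation}
Put $p=\lceil H\rceil$. Let $\omega_J(k)$ be the distance, in the uniform norm on an
interval $J$, from $k$ to the polynomials of degree at most $p$.

\begin{lem}\label{lem:poly}
{\rm(i)} If $\R$ is divided into intervals $J$ of length $w$, then
$\sum_J\omega_J(k)^2\le Cw^{2H}\|k\|_f^2$.

{\rm(ii)} Divide an interval $J$ into $2p+1$ equal parts $J'$. If $G,G'$ are
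continuous and nonnegative on $J$, then
$$
\sup_J|G-G'|\le C\Big\{\omega_J(G-G')+\sum_{J'}\big(\min_{J'}G+\min_{J'}G'\big)\Big\}.
$$
\end{lem}

\begin{proof}
(i) Since $f\le C|\lambda|^{-2H-1}$, it suffices to prove the bound with
$\int|\lambda|^{2H+1}|\widehat k|^2$ in place of $\|k\|_f^2$. By scaling, take $w=1$.
Split $k$ at the frequency $|\lambda|=1$. Apply (\ref{eqn:sob}) to the high-frequency
part, and to the $(p+1)$-th derivative of the low-frequency part. Taylor's formula
gives the claim.

(ii) Let $P$ be a best approximating polynomial, and let $v$ be the quantity in braces.
In each $J'$ we have $P\le v$ where $G$ is minimal, and $P\ge-v$ where $G'$ is
minimal. So $|P|\le v$ somewhere in $J'$. Taking every other $J'$, we get
$p+1$ such points at mutual distance at least $|J|/(2p+1)$.
Lagrange interpolation gives $\sup_J|P|\le Cv$.
\end{proof}

\subsection{Reference processes and the constant $e_H$}\label{sec:ref}

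A \emph{reference process of range} $R$ is a continuous centered stationary Gaussian process $Y$
whose covariance vanishes at lags $|t|\ge R$, and whose spectral density
satisfies $g\le(1-\varepsilon)f_{H,1/R}$ for some $\varepsilon>0$.
For each $\varepsilon\in(0,1/4)$ we fix one, denoted by $Y^\varepsilon$, with $R\ge1/\varepsilon$ and
\begin{equation}\label{eqn:geps}
(1-2\varepsilon)f_{H,\varepsilon}\le g\le(1-\varepsilon)f_{H,\varepsilon}.
\end{equation}
To construct it, multiply the covariance belonging to $(1-\frac32\varepsilon)f_{H,\varepsilon}$ by
$\varphi(t/R)$, where $\varphi$ is smooth, positive definite and supported in $[-1,1]$,
with $\varphi(0)=1$. The spectral density is then convolved with a rapidly
decreasing approximate identity. Since
$|\log f_{H,\varepsilon}(\lambda-u)-\log f_{H,\varepsilon}(\lambda)|\le(2H+1)\log(1+|u|/\varepsilon)$,
(\ref{eqn:geps}) holds for large $R$.

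\begin{lem}\label{lem:split}
Let $Y$ be a reference process. For all small $\delta>0$, with $\tau=\delta^{1/H}$,
we can write
$$
X(\tau s)=\delta\,\{Y(s)+Z(s)\},
$$
where $Z$ is a stationary Gaussian process independent of $Y$. If $Y=Y^\varepsilon$, then
for small $\delta$ and $T\ge1$,
\begin{equation}\label{eqn:Zball}
-\log\rP\Big(\sup_{[0,T/\tau]}|Z|\le\varepsilon^{1/4}\Big)\le C\varepsilon^{1/(4H+4)}\,T/\tau .
\end{equation}
\end{lem}

\begin{proof}
Write $f=wf_{H,1}$. By (A), $w$ is bounded above and below, and $w\to1$ at infinity.
The process $\delta^{-1}X(\tau s)$ has density $w(\lambda/\tau)f_{H,\tau}(\lambda)$.
For $M$ large and $\tau\le1/R$, this is at least $g$ on $|\lambda|\ge M\tau$.
On $|\lambda|\le M\tau$ it is at least $c_M\tau^{-2H-1}$, which exceeds $\sup g$ for small $\tau$.
So the difference $z$ of the two densities is nonnegative, and it defines $Z$.

Let $Y=Y^\varepsilon$ and let $\tau$ be small. On $|\lambda|>\sqrt\varepsilon$, (\ref{eqn:geps}) gives
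$z\le C\varepsilon f_{H,\tau}$. On $|\lambda|\le\sqrt\varepsilon$ we have
$z\le Cf_{H,\tau}\le C\varepsilon f_{H+1,\tau}$. Split $Z$ into the corresponding two
independent parts, and apply Lemma \ref{lem:ball} to each with $\eta=\varepsilon^{1/4}/2$.
\end{proof}

A \emph{block} consists of $n\ge2$ independent copies $Y_1,\dots,Y_n$ of a
reference process, observed on $[0,L]$. For an array $v=(v_j(s))$ of nonnegative
numbers, indexed by $1\le j<n$ and rational $s\in[0,L]$, define
\begin{align*}
A(v)&=\{Y_{j+1}(s)-Y_j(s)+v_j(s)\ge0\mbox{ for all }j,s\},\\
\Psi(v)&=-\log\inf_{\xi}\rE[\1_{A(v)}e^{\xi}],
\end{align*}
where $\xi$ runs over the Gaussian Hilbert space of the block.
For the constant array $v\equiv d$ we write $\Psi(d)$. Set
\begin{equation}\label{eqn:eH}
e_H=\sup\frac{\Psi(1)}{n(L+R)},
\end{equation}
the supremum being over all reference processes, with their ranges $R$, and all $n,L$.

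\begin{lem}\label{lem:block}
\begin{description}
\item[(i)] $0<e_H<\infty$. For every $d>0$, $\sup\Psi(d)/(n(L+R))=e_Hd^{-1/H}$.
\item[(ii)] A centered law $\mu$ carried by $A(v)$ satisfies $\rD(\mu|\rP)\ge\Psi(v)$.
\item[(iii)] If $v$ is random and $\rE v_j(s)\le d$ for all $j,s$, then $\rE\Psi(v)\ge\Psi(d)$.
\item[(iv)] There is $\xi$ such that $\1_{A(1)}e^{\xi+\Psi(1)}$ is the density of a centered
probability law.
\end{description}
\end{lem}

\begin{proof}
The symmetric event $U=\{\max_j\sup_{[0,L]}|Y_j|\le1/2\}$ lies in $A(1)$. Hence
\begin{equation}\label{eqn:cosh}
\rE[\1_{A(1)}e^\xi]\ge\rE[\1_U\cosh\xi]\ge\rP(U).
\end{equation}
Lemma \ref{lem:ball} gives $\Psi(1)\le C_Hn(L+R)$. Also $\Psi(1)\ge-\log\rP(A(1))>0$ if
$Y\neq0$. The map $Y\mapsto d\,Y(d^{-1/H}\cdot)$ permutes the reference processes and
multiplies the range by $d^{1/H}$. This proves (i).

Part (ii) is the inequality $\rD(\mu|\rP)\ge\rE_\mu\xi-\log\rE[\1_{A(v)}e^\xi]$.

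The function $\Psi$ is decreasing in $v$. It is convex by Pr\'ekopa's theorem, and
lower semicontinuous under pointwise convergence by Fatou's lemma. Apply these
properties to the empirical means of independent copies of $v$. The law of large
numbers gives (iii).

The function $\xi\mapsto\rE[\1_{A(1)}e^\xi]$ is convex and continuous. By
(\ref{eqn:cosh}) it tends to infinity with $\|\xi\|$, since
$\rP(|\xi|\le M)\le M/\|\xi\|$. So it has a minimizer, and the vanishing of the
derivative there is (iv).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Lemmas}

Define the pressure and the free energy by
$$
\Pi(u)=\frac{e_H}{H}\,\rho(q(u))^{1+1/H},\qquad
\kappa=\int_0^1\Big(\frac{q(u)^2}{2\sigma^2}+e_H\,q'(u)^{-1/H}\Big)du .
$$
By (\ref{eqn:rho}) and $q'=1/\rho(q)$, we have $\Pi'=-q/\sigma^2$ and $\Pi(0)=\Pi(1)=0$.
In particular $\int\Pi q'=\sigma^{-2}\int q^2$. The function
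$d\mapsto\Pi(u)d+e_Hd^{-1/H}$ is minimal at $d=q'(u)$. Therefore
\begin{equation}\label{eqn:dual}
\kappa=\int_0^1\inf_{d>0}\{\Pi(u)d+e_Hd^{-1/H}\}\,du-\frac1{2\sigma^2}\int_0^1q^2\,du .
\end{equation}

The proof rests on three lemmas. Each of them concerns sequences indexed by
$(N,T)$. We write $\rS$ for the Shannon entropy of a discrete random variable.

\begin{lem}\label{lem:lower}
Let $\rD(Q|\rP)<\infty$. Let $h=(h_i(t))_{1\le i<N,\,0\le t\le T}$ be a function of
the paths which takes countably many values, each of them a family of step functions
of either sign. Assume that $\rS(h)$ and $\rE_Q\sup|h|$ are finite, and that
$G_i(t)\ge\delta h_i(t)$ for all $i,t$, $Q$-almost surely. Then
$$
\rD(Q|\rP)+\rS(h)\ge\kappa V+\frac1\tau\sum_i\Pi(i/N)\int_0^T\rE_Qh_i(t)\,dt-o(V).
$$
\end{lem}

\begin{lem}\label{lem:upper}
For each $\varepsilon\in(0,1/4)$ there is a continuous stationary process $\Gamma^{H,\varepsilon}$ of mean one,
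depending only on $H$ and $\varepsilon$, with the following property. Given $f,r,\alpha$,
there are laws $Q'$ carried by $\cW$ such that
\begin{align}
\limsup V^{-1}\rD(Q'|\rP)&\le\kappa+C\varepsilon^{1/(4H+4)},\label{eqn:up1}\\
\limsup\big\langle\rd_r(G^{i,t}[Q'],\Gamma^{H,\varepsilon})\big\rangle_\alpha&\le C\varepsilon^{1/4}.\label{eqn:up2}
\end{align}
\end{lem}

\begin{lem}\label{lem:stable}
Let $0<\Delta\le1$. Let $Q,Q'$ be carried by $\cW$, and let their entropies with respect to $\rP$
be at most $(\kappa+\Delta)V+o(V)$. Then
$$
\limsup\big\langle\rd_r(G^{i,t}[Q],G^{i,t}[Q'])\big\rangle_\alpha\le C\Delta^{1/(2H+3)} .
$$
\end{lem}

If $Q$ is carried by $\cW$, then $\rD(Q|\rP)=\rD(Q|\P_{N,T})-\log\rP(\cW)$.
So Lemma \ref{lem:lower} with $h=0$ and Lemma \ref{lem:upper} imply
\begin{equation}\label{eqn:free}
-\log\rP(\cW)=\kappa V+o(V).
\end{equation}
In the proofs of the first two lemmas we fix a large integer $k$ and divide the labels into the
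groups $I_a=\{i:(a-1)/k<i/N\le a/k\}$, $1\le a\le k$.

\subsection{Proof of Lemma \ref{lem:lower}}

\noindent{\it Step 1: Choice of blocks.}
Put $\widetilde G_i(s)=\delta^{-1}G_i(\tau s)-h_i(\tau s)\ge0$, and
$$
\bar d_a=\frac kV\sum_{i:\ i,\,i+1\in I_a}\int_0^{T/\tau}\rE_Q\widetilde G_i(s)\,ds .
$$
It is enough to argue along subsequences on which $\bar d_a\to d_a\in[0,\infty]$ for
every $a$. If $d_a<\infty$, choose any $d_a'>d_a$, any reference process of range $R_a$,
and any $n_a,L_a$. Let $\Psi_a$ be the function $\Psi$ of this block. If $d_a=\infty$,
choose any reference process; no block will be used in that group.

By Lemma \ref{lem:split}, write $X_i(\tau s)=\delta\{Y_i(s)+Z_i(s)\}$, where $Y_i$ is
the reference process chosen for the group of $i$. Lift $Q$ to a law of $(Y,Z)$ by
using the same density. The entropy does not change.

\medskip
\noindent{\it Step 2: The cost of the mean.}
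Consider the Gaussian variable
$$
\zeta=\frac1{\tau\delta}\sum_i\Pi(i/N)\int_0^TG_i\,dt
=N^2\delta\sum_{i=1}^N\Big\{\Pi\Big(\frac{i-1}N\Big)-\Pi\Big(\frac iN\Big)\Big\}\int_0^TX_i\,dt .
$$
The variance of $\int_0^TX\,dt$ is $\sigma^2T+o(T)$. By (\ref{eqn:units}) and
$\Pi'=-q/\sigma^2$, we get $\|\zeta\|^2=V\sigma^{-2}\int q^2+o(V)$.

Let $\mu$ be the conditional law of $Y$ given $(Z,h)$ under $Q$. Conditioning on $h$
raises the mean relative entropy by at most $\rS(h)$. By the chain rule,
$$
\rD(Q|\rP)+\rS(h)\ge\rD(Q_Z|\rP_Z)+\rE_Q\rD(\mu|\rP_Y).
$$
Split $\zeta$ into its $Y$-part and its $Z$-part, and apply (\ref{eqn:center}) to both
terms. This gives
\begin{equation}\label{eqn:step2}
\rD(Q|\rP)+\rS(h)\ge\rE_Q\zeta-\frac V{2\sigma^2}\int q^2+\rE_Q\rD(\mu^\circ|\rP_Y)-o(V).
\end{equation}
If $\Pi_a$ is the minimum of $\Pi$ on $[(a-1)/k,a/k]$, then
\begin{equation}\label{eqn:step2b}
\rE_Q\zeta\ge\frac1\tau\sum_i\Pi(i/N)\int_0^T\rE_Qh_i\,dt+\frac Vk\sum_a\Pi_a\bar d_a .
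\end{equation}

\medskip
\noindent{\it Step 3: The cost of the fluctuations.}
Put $v_i(s)=\rE_Q[\widetilde G_i(s)\,|\,Z,h]$. Under $\mu^\circ$ we have
$Y_{i+1}-Y_i+v_i\ge0$. In $I_a\times[0,T/\tau]$ place a grid of blocks with periods
$n_a$ and $L_a+R_a$, and keep the blocks $B$ which fit completely. They are independent
under $\rP_Y$. Superadditivity of entropy and Lemma \ref{lem:block}(ii) give
$$
\rD(\mu^\circ|\rP_Y)\ge\sum_a\sum_B\Psi_a(v|_B).
$$
Average this over all translations of the grids. The possible positions of a block in the group $a$
form a set of measure $V/k-o(V)$. Since $v\ge0$, each entry of $v|_B$, averaged over
these positions and over $Q$, is at most $(1+o(1))\bar d_a\le d'_a$. By
Lemma \ref{lem:block}(iii),
$$
\rE_Q\rD(\mu^\circ|\rP_Y)\ge\frac Vk\sum_{a:\,d_a<\infty}\frac{\Psi_a(d'_a)}{n_a(L_a+R_a)}-o(V).
$$
Insert this and (\ref{eqn:step2b}) into (\ref{eqn:step2}), divide by $V$, and take the lower limit.
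Then optimize the blocks by Lemma \ref{lem:block}(i), and let $d_a'\downarrow d_a$.
Apart from the term containing $h$, the lower bound is at least
$$
\frac1k\sum_a\inf_{d>0}\{\Pi_ad+e_Hd^{-1/H}\}-\frac1{2\sigma^2}\int q^2 .
$$
This does not depend on the subsequence, and by (\ref{eqn:dual}) it tends to $\kappa$ as
$k\to\infty$. \qed

\subsection{Proof of Lemma \ref{lem:upper}}

\noindent{\it Step 1: The process $\Gamma^{H,\varepsilon}$.}
Take $Y=Y^\varepsilon$, with density $g$ and range $R$, and put $\eta=\varepsilon^{1/4}$.
By (\ref{eqn:sob}) there is $C_\varepsilon\ge1$ such that
\begin{equation}\label{eqn:Ceps}
\sum_{l\in\Z}\sup_{[l,l+1]}|u|^2\le C_\varepsilon\|u\|_g^2 .
\end{equation}
Choose $n,L$ so that $b=1/n+R/L$ satisfies $C_\varepsilon b\le\varepsilon^2$.
Take independent copies $Y_j$, $j\in\Z$, and place on $\Z\times\R$ a grid of blocks with
periods $n$ and $L+R$. Weight each block by the density in
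Lemma \ref{lem:block}(iv). Distinct blocks are independent, and the law on a bounded region involves only
the blocks within distance $R$ of it. So this defines a centered law of the whole
family. Translate the grid uniformly at random, and set
$$
\Gamma^{H,\varepsilon}_j(s)=1+Y_{j+1}(s)-Y_j(s).
$$
This process is stationary, has mean one, and has integrable local suprema.

\medskip
\noindent{\it Step 2: Gluing the blocks.}
Let $q_k$ be the piecewise linear interpolation of $q$ at the points $a/k$, and let
$d_a$ now denote its slopes. Put $\delta^{(a)}=\delta d_a$ and $\tau^{(a)}=\tau d_a^{1/H}$.
For $i\in I_a$, write
$$
X_i(\tau^{(a)}s)=\delta^{(a)}\{Y_i(s)+Z_i(s)\}
$$
by Lemma \ref{lem:split}. In each $I_a\times[0,T/\tau^{(a)}]$ fix a translate of the grid, and keep the blocks
which fit completely. The estimates below are uniform in these translates.

Let $\nu$ be the law of $Y$ with these blocks weighted as in Step 1. It is a centered
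convex perturbation of $\rP_Y$. Where it is positive, its density is $e^{\xi+M\Psi(1)}$,
where $M$ is the number of blocks and $\|\xi\|^2=O(V)$. By (\ref{eqn:eH}),
\begin{equation}\label{eqn:MPsi}
M\Psi(1)\le\frac Vk\sum_ae_Hd_a^{-1/H}+o(V).
\end{equation}

Let $a(i)$ be the group of $i$. Define $m_1=-N\delta x_0$ and
$$
m_{i+1}-m_i=(\tfrac12+\eta)\big(\delta^{(a(i))}+\delta^{(a(i+1))}\big).
$$
Then $m_i/(N\delta)=q_k(i/N)+O(\eta)+o(1)$. Let $\chi$ be the convolution of
$\1_{[-1,T+1]}$ with a fixed smooth probability density supported in $[-1,1]$.
Then $\chi=1$ on $[0,T]$, and (A) gives $\|\chi\|_f^2=T/\sigma^2+o(T)$.
The translation which adds $m_i\chi$ to $X_i$ for every $i$ is given by an element
$\zeta=\zeta_Y+\zeta_Z$ with
\begin{equation}\label{eqn:shift}
\tfrac12\|\zeta\|^2\le V\Big(\frac1{2\sigma^2}\int q_k^2+C\eta\Big)+o(V).
\end{equation}

Call $(i,s)\in I_a\times[0,T/\tau^{(a)}]$ a \emph{seam point} if it lies in no block, or in the first or the
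last row of a block. Define
\begin{align*}
K_Y&=\{|Y_i(s)|\le\tfrac12\mbox{ at all seam points}\}\cap\{|\xi+\zeta_Y|\le\|\xi+\zeta_Y\|\},\\
K_Z&=\{|Z_i(s)|\le\eta\mbox{ for all $i$ and }0\le s\le T/\tau^{(a(i))}\}.
\end{align*}
The seam points are covered by time intervals of length at least $R$, of total
length at most $CbV+o(V)$. Here we used $1/d_a\le\sup\rho$.
Lemma \ref{lem:gauss}(iii), Royen's inequality, Lemma \ref{lem:ball} and (\ref{eqn:Zball}) give
\begin{equation}\label{eqn:seam}
-\log\nu(K_Y)\le CbV+o(V),\qquad-\log\rP(K_Z)\le C\varepsilon^{1/(4H+4)}V .
\end{equation}

Sample $Y$ from $\nu(\cdot|K_Y)$ and, independently, $Z$ from $\rP(\cdot|K_Z)$.
Then translate by $\zeta$. On $[0,T]$ the resulting paths are
\begin{equation}\label{eqn:Xprime}
X_i'(t)=m_i+\delta^{(a)}\{Y_i(t/\tau^{(a)})+Z_i(t/\tau^{(a)})\},\qquad i\in I_a .
\end{equation}
They are ordered. Indeed, if $i$ and $i+1$ belong to one block at time $t$, then
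$1+Y_{i+1}-Y_i\ge0$, and the extra spacing $2\eta\delta^{(a)}$ absorbs $Z$. Otherwise both
are at seam points, and the definition of $m_{i+1}-m_i$ separates them.

By (\ref{eqn:CM}), the entropy of the law of $X'$ is at most
$$
M\Psi(1)-\log\nu(K_Y)-\log\rP(K_Z)+\rE[\xi+\zeta_Y]+\rE\zeta_Z+\tfrac12\|\zeta\|^2 ,
$$
where the expectations are taken before the translation.
The first expectation is $O(\sqrt V)$ by the definition of $K_Y$. The second is zero by
symmetry. Let $Q'$ be the mixture of these laws over uniform translates of the grids.
Entropy is convex, so (\ref{eqn:MPsi})--(\ref{eqn:seam}) give (\ref{eqn:up1}) if $k$ is large.

\medskip
\noindent{\it Step 3: The local law.}
By Lemma \ref{lem:gauss}(i) and (\ref{eqn:seam}), we can couple $Y\sim\nu(\cdot|K_Y)$ with
$\widetilde Y\sim\nu$ so that $\rE\sum_i\|Y_i-\widetilde Y_i\|_g^2\le CbV+o(V)$.
By (\ref{eqn:Ceps}) and the choice of $b$, the expected uniform distance between $Y$ and $\widetilde Y$
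on a window of fixed size has bulk average at most $C\varepsilon+o(1)$.
By (\ref{eqn:Xprime}), a gap of $X'$ inside the group $a$, measured in the units
$\delta^{(a)},\tau^{(a)}$, differs from $1+Y_{i+1}-Y_i$ by at most $4\eta$.
After the mixing over grids, $1+\widetilde Y_{i+1}-\widetilde Y_i$ has exactly the local law of
$\Gamma^{H,\varepsilon}$, except for a vanishing fraction of points $(i,t)$ near the borders of the groups.

This proves (\ref{eqn:up2}), with $2r$ in place of $r$, in the units $\delta^{(a)},\tau^{(a)}$.
In the bulk, $\delta_i/\delta^{(a(i))}\to1$ uniformly as $k\to\infty$. The law of
$\Gamma^{H,\varepsilon}$ varies continuously in $\rd_r$ under a change of units.
So (\ref{eqn:up2}) holds if $k$ is large. \qed

\subsection{Proof of Lemma \ref{lem:stable}}

\noindent{\it Step 1: Gaps return close to zero.}
Fix $\ell>0$. Divide $[0,T]$, up to a remainder, into intervals $J'$ of length $\ell\tau$.
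In this proof $i$ runs over $\alpha N/2\le i\le(1-\alpha/2)N$, where $\Pi(i/N)\ge\Pi_*>0$.
Put
$$
n_{i,J'}=\Big\lfloor\Pi_*\ell\,\delta^{-1}\min_{J'}G_i\Big\rfloor .
$$
Let $h_i=n_{i,J'}/(\Pi_*\ell)$ on $J'$, and let $h=0$ elsewhere. A variable $n$ with values in
$\{0,1,\dots\}$ satisfies $\rS(n)\le\frac12\rE n+1$, by comparison with a
geometric law. There are at most $V/\ell$ pairs $(i,J')$. So Lemma \ref{lem:lower} gives
$$
\sum\rE_Qn_{i,J'}\le\Delta V+\frac12\sum\rE_Qn_{i,J'}+\frac V\ell+o(V).
$$
It follows that
\begin{equation}\label{eqn:contact}
\frac\ell V\sum_{i,J'}\rE_Q\Big[\delta^{-1}\min_{J'}G_i\Big]\le C\Big(\frac1\ell+\Delta\Big)+o(1).
\end{equation}
The same bound holds for $Q'$.

\medskip
\noindent{\it Step 2: Coupling.}
By (\ref{eqn:free}), the entropies of $Q$ and $Q'$ with respect to $\P_{N,T}$ are at most
$\Delta V+o(V)$. Using Lemma \ref{lem:gauss}(i) twice, we couple $X\sim Q$ and $X'\sim Q'$ so that
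$$
\rE\sum_{j=1}^N\|X_j-X_j'\|_f^2\le8\Delta V+o(V).
$$
Collect the intervals $J'$ into consecutive groups $J$ of $2p+1$.
Since $\tau^{2H}=\delta^2$, Lemma \ref{lem:poly}(i) gives
$$
\frac\ell V\sum_{i,J}\rE\big[\delta^{-2}\omega_J(G_i-G_i')^2\big]\le C\ell^{2H+1}\Delta+o(1).
$$
By Lemma \ref{lem:poly}(ii), (\ref{eqn:contact}) and the Cauchy--Schwarz inequality,
$$
\frac\ell V\sum_{i,J}\rE\Big[\delta^{-1}\sup_J|G_i-G_i'|\Big]
\le C\Big(\frac1\ell+\Delta+\ell^{H+1/2}\Delta^{1/2}\Big)+o(1).
$$
Take $\ell=\Delta^{-1/(2H+3)}\ge1$. In the bulk, $\delta_i/\delta$ is bounded above and below.
Hence each window in the definition of $\rd_r$ is covered by a bounded number of neighboring
pairs $(i,J)$, and the lemma follows. \qed

\subsection{Proof of Theorem \ref{thm:main}}

If $Q$ is admissible, then $\rD(Q|\rP)=\kappa V+o(V)$ by (\ref{eqn:free}). Apply
Lemma \ref{lem:stable} to $Q$ and the law $Q'$ of Lemma \ref{lem:upper}. For small $\varepsilon$ we obtain
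\begin{equation}\label{eqn:cauchy}
\limsup\big\langle\rd_r(G^{i,t}[Q],\Gamma^{H,\varepsilon})\big\rangle_\alpha\le C\varepsilon^{c}.
\end{equation}
Use this for one fixed $f$ and $Q=\P_{N,T}$. By the triangle inequality, the laws of
$\Gamma^{H,\varepsilon}$ are Cauchy for every $\rd_r$ as $\varepsilon\to0$. Let $\Gamma^H$ be their limit.
It depends only on $H$, is stationary, and has mean one. Letting $\varepsilon\to0$ in
(\ref{eqn:cauchy}) proves the convergence for all $f$ and $Q$. The limit is nonnegative
because the processes $G^{i,t}$ are. \qed

\medskip
\noindent{\bf Remark 1} \
The limit can also be read from a single sample. Let $\Phi$ be a bounded Lipschitz function
of the gaps in a fixed window, and let $\varepsilon>0$. Then there is $c>0$ such that, for large $N$ and $T$,
$$
\P_{N,T}\Big(\big|\langle\Phi(G^{i,t})-\rE\Phi(\Gamma^H)\rangle_\alpha\big|>\varepsilon\Big)\le e^{-cV}.
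$$
Otherwise, along a subsequence, conditioning on a deviation of one sign would give
admissible laws that violate Theorem \ref{thm:main}.

\section{Level Repulsion}\label{sec:rep}

We prove Theorem \ref{thm:repulsion}. Fix $f=f_{H,1}$, $Q=\P_{N,T}$ and $\alpha=1/4$.
Write $F=F_H$, $\Gamma(s)=\Gamma^H_0(s)$ and $\vartheta=1+1/H$.
Here $\gamma$ is the standard Gaussian measure on $\R$.

\subsection{The upper bound}

\noindent{\it Step 1: Independent bumps.}
Fix $y\in(0,1)$. Let $\varphi$ be smooth and supported in $(-1/2,1/2)$, with
$0\le\varphi\le1$ and $\varphi(0)=1$. For each even $i\in[N/4,3N/4]$, put
$w_i=C_0(y\delta_i)^{1/H}$. Let $t_{ij}$ be the points in $[1,T-1]$ of a grid of mesh $w_i$, and set
$$
b_{ij}(t)=y\delta_i\,\varphi((t-t_{ij})/w_i).
$$
For fixed $i$ these functions have disjoint supports. We have $1/f=(1+\lambda^2)^{H+1/2}$,
so interpolation between Sobolev norms of integer order gives
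$$
\Big\|\sum_jc_jb_{ij}\Big\|_f^2\le C(y\delta_i)^2w_i^{-2H}\sum_jc_j^2\le\sum_jc_j^2
$$
if $C_0$ is large. Hence the covariance of $X$ dominates $\sum_jb_{ij}\otimes b_{ij}$.
Under $\rP$ we can therefore write
$$
X_{i+1}=U_{i+1}+\sum_j\xi_{ij}b_{ij},
$$
where the $\xi_{ij}$ are independent standard Gaussian variables, independent of the Gaussian process $U_{i+1}$.
Let $U$ consist of all the $U_{i+1}$ and all the remaining paths.

No gap at any time involves two of the $\xi_{ij}$. So under $\P_{N,T}$, given $U$, the
$\xi_{ij}$ are independent, and each has the law $\gamma$ conditioned on an interval
$[l_{ij},u_{ij}]$. Put
$$
\Lambda_{ij}=\log\frac{\gamma([l_{ij}-1,u_{ij}+1])}{\gamma([l_{ij},u_{ij}])}\ge0 .
$$

\medskip
\noindent{\it Step 2: Relaxing the constraint.}
Let $\cW'$ be the event obtained from $\cW$ by requiring only
$G_i,G_{i+1}\ge-y\delta_i$ for the even $i$ above. It holds whenever every $\xi_{ij}$ lies in its
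enlarged interval. By Jensen's inequality,
$$
\sum_{i,j}\rE_Q\Lambda_{ij}\le\log\frac{\rP(\cW')}{\rP(\cW)}\le CyV+o(V).
$$
The last bound follows from (\ref{eqn:free}) and Lemma \ref{lem:lower}, applied to
$\rP(\cdot|\cW')$ with the constant $h=-Cy$. There are at least $cVy^{-1/H}$ bumps.
So the average of $\rE_Q\Lambda_{ij}$ over the bumps is at most $Cy^\vartheta+o(1)$.

\medskip
\noindent{\it Step 3: An inequality between scales.}
Fix one bump, drop its indices, and put $\mathcal G=G_i(t_{ij})/\delta_i$.
Then $\mathcal G=y(\xi+x)$, where $x$ is a function of $U$ and $x\ge-l$. Let $A\ge2$ be an integer.

If $l\ge-A$, then $\gamma([l-1,l])\ge c_A\gamma([l,\infty))$. If $u\le0$, then
$\gamma([u,u+1])\ge c\gamma((-\infty,u])$. In both cases $\Lambda$ is bounded below by a positive constant
depending on $A$. So these cases together have probability at most $C_A\rE_Q\Lambda$.

In the remaining case $[l,u]\supset[-1,0]$ and $x>A$. With $m=\lfloor x\rfloor$,
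$$
Q(\mathcal G<y\,|\,U)\le Ce^{-(m-1)^2/2},\qquad
Q(\mathcal G<(m+1)y\,|\,U)\ge Q(\xi\le0\,|\,U)\ge c .
$$
Consequently,
$$
Q(\mathcal G<y)\le C_A\rE_Q\Lambda+C\sum_{m\ge A}e^{-(m-1)^2/2}\,Q(\mathcal G<(m+1)y),
$$
with $C$ independent of $A$. Average over the bumps and over translations of the grids.
This is an average over $(i,t)$ with bounded weights, so Theorem \ref{thm:main} yields
$$
F(y)\le C_Ay^\vartheta+C\sum_{m\ge A}e^{-(m-1)^2/2}F(2(m+1)y),\qquad0<y<1 .
$$
Choose $A$ so that $C\sum_{m\ge A}(2m+2)^\vartheta e^{-(m-1)^2/2}\le1/2$. For $y_0>0$, the number
$M=\sup_{y\ge y_0}F(y)/y^\vartheta$ is finite and satisfies $M\le1+C_A+M/2$. Letting $y_0\to0$, we get
\begin{equation}\label{eqn:Fup}
F(y)\le Cy^\vartheta\qquad\mbox{for all }y>0 .
\end{equation}

\subsection{The lower bounds}

For $Q=\P_{N,T}$, (\ref{eqn:contact}) holds with $\Delta=0$. By Theorem \ref{thm:main},
$\rE\min_{[0,\ell]}\Gamma\le C/\ell$ for all $\ell>0$. Thus $\Gamma$ goes below $y$ during $[0,2C/y]$
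with probability at least $1/2$. Cover this interval by intervals of length $w$. Stationarity gives
\begin{equation}\label{eqn:hit}
{\rm Prob}\Big(\min_{[0,w]}\Gamma<y\Big)\ge c\,yw,\qquad0<y,w\le1 .
\end{equation}
It remains to show that such a visit lasts for a time of order $y^{1/H}$. For this we need to
control increments on the rare event that the gap is small.

\begin{lem}\label{lem:incr}
Let $s,z,b>0$. If $H<1$, then
\begin{equation}\label{eqn:inc1}
{\rm Prob}\big(\Gamma(0)+\Gamma(s)\le b,\ |\Gamma(s)-\Gamma(0)|>z\big)\le Cb^\vartheta e^{-cz^2/s^{2H}} .
\end{equation}
If $H<2$, then
\begin{equation}\label{eqn:inc2}
{\rm Prob}\big(|\Gamma(s)-2\Gamma(0)+\Gamma(-s)|>z\big)\le2e^{-cz^2/s^{2H}} .
\end{equation}
\end{lem}

\begin{proof}
The law $\P_{N,T}$ is invariant under $t\mapsto T-t$. By Theorem \ref{thm:main}, $\Gamma$ is
invariant under time reversal, so the pair $(\Gamma(0),\Gamma(s))$ is exchangeable.
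Choose points $(i,t)$ along which $\mathcal G=G_0^{i,t}$ converges to $\Gamma$ in every $\rd_r$.

Let $H<1$. Since $f\le|\lambda|^{-2H-1}$, the variance of $\mathcal G(s)-\mathcal G(0)$ under $\rP$ is at most
$Cs^{2H}$. The law $\P_{N,T}$, conditioned further on $\mathcal G(0)+\mathcal G(s)\le b$, is a convex
perturbation of $\rP$, and Lemma \ref{lem:gauss}(ii) applies to it.
Suppose that $b$ is not an atom of $\Gamma(0)+\Gamma(s)$, and that the event
$\{\Gamma(0)+\Gamma(s)\le b\}$ has positive probability. Then the conditional mean of
$\mathcal G(s)-\mathcal G(0)$ converges to that of $\Gamma(s)-\Gamma(0)$, which is zero by exchangeability.
By (\ref{eqn:Fup}) the conditioning event has probability at most $Cb^\vartheta$ in the limit. This gives
(\ref{eqn:inc1}) for such $b$, and for all $b$ by approximation from above.

For $H<2$ the second difference has variance at most $Cs^{2H}$ under $\rP$. Its mean under $\P_{N,T}$ tends
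to zero, because $\Gamma$ is stationary. So Lemma \ref{lem:gauss}(ii) gives (\ref{eqn:inc2}).
\end{proof}

\noindent{\it The case $0<H<1$.}
Put $w=y^{1/H}$. Let $M\ge1$, and let $z_k=c_1My2^{-kH/2}$, where $c_1$ is chosen so that
$\sum_{k\ge1}z_k=My$. Suppose that $\Gamma(t_*)<y$ for some $t_*\in[0,w)$, while $\Gamma(0)>(M+1)y$.
Let $t_k$ be the largest multiple of $2^{-k}w$ not exceeding $t_*$. The inequality
$$
\Gamma(t_k)>y+\sum_{j>k}z_j
$$
holds for $k=0$ and fails for large $k$. At its first failure, $t_{k-1}$ and $t_k$ are neighbors in
the grid of mesh $2^{-k}w$, and
$$
\Gamma(t_k)\le2My,\qquad\Gamma(t_{k-1})-\Gamma(t_k)>z_k .
$$
If this difference lies in $(2^jz_k,2^{j+1}z_k]$, then $\Gamma(t_{k-1})+\Gamma(t_k)\le2^{j+3}My$.
By (\ref{eqn:inc1}), the event we supposed has probability at most
$$
C\sum_{k\ge1}\sum_{j\ge0}2^k(2^jMy)^\vartheta\exp(-c\,4^j2^{kH}M^2)\le Ce^{-cM^2}y^\vartheta .
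$$
For a large fixed $M$ this is less than half of the lower bound $cy^\vartheta$ in (\ref{eqn:hit}).
Hence $F((M+2)y)\ge cy^\vartheta/2$.

\medskip
\noindent{\it The case $1\le H<2$.}
Let $y$ be small, and define $w$ by $w^{2H}=y^2/(M|\log y|)$. Let $P$ be the affine function which agrees
with $\Gamma$ at $-w$ and $2w$. By successive midpoint interpolation,
$\sup_{[-w,2w]}|\Gamma-P|$ is at most the sum over $k\ge1$ of the largest of $2^{k-1}$ second
differences of step $3w2^{-k}$. Apply (\ref{eqn:inc2}) with $z=c_1y2^{-kH/2}$. For a large fixed $M$,
the supremum is at most $y$ outside an event of probability $y^4$.

Suppose that this bound holds and that $\Gamma(t_*)<y$ for some $t_*\in[0,w]$. Then $P(t_*)\le2y$.
As $P\ge0$ on $[-w,2w]$, we get $P\le6y$ there, and $\Gamma(0)\le7y$.
By (\ref{eqn:hit}), $F(8y)\ge cyw-y^4$. This is the stated bound.

\medskip
\noindent{\it Absence of collisions.}
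Let $H<2$, and choose $a$ with $H/(1+H)<a<\min(H,1)$. By (\ref{eqn:inc2}) and midpoint interpolation,
$\Gamma$ is almost surely locally H\"older continuous of order $a$. If $\Gamma$ had a zero, then
$\Gamma^{-1/a}$ would not be integrable near it. But $1/a<\vartheta$, so (\ref{eqn:Fup}) gives
$\rE\,\Gamma(0)^{-1/a}<\infty$. By stationarity there is almost surely no zero.
This completes the proof of Theorem \ref{thm:repulsion}. \qed

\section{The Determinantal Case $H=1/2$}\label{sec:sine}

We prove Theorem \ref{thm:sine} by showing that Dyson's model is admissible.
Take $f(\lambda)=(1+\lambda^2)^{-1}$, so that $dX=dB-X\,dt$ and $\sigma=1$.
Consider the semigroup of $N$ such particles, killed at the boundary of the Weyl chamber.
It is self-adjoint in $L^2$ of the stationary Gaussian measure restricted to the chamber.
The Vandermonde determinant $\mathsf h(x)=\prod_{i<j}(x_j-x_i)$ is a positive eigenfunction,
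with eigenvalue $e^{-\theta T}$ at time $T$, where $\theta=N(N-1)/2$. This is therefore the norm of the
semigroup, and $\rP(\cW)\le e^{-\theta T}$.

On $[0,T]$, the stationary Dyson model is the law $Q$ with
$$
\frac{dQ}{d\rP}=\1_\cW\,e^{\theta T}\,\frac{\mathsf h(X(0))\,\mathsf h(X(T))}{\|\mathsf h\|_{L^2}^2}.
$$
Its entropy is $\rD(Q|\rP)=\theta T+c_N$, where $c_N$ is finite and independent of $T$. Hence
$$
\theta T\le-\log\rP(\cW)\le\theta T+c_N,\qquad\rD(Q|\P_{N,T})\le c_N .
$$
Take $T=N+c_N$. Since $V=N^2T$, the sequence $Q$ is admissible, and (\ref{eqn:free}) gives $\kappa=1/2$.
On the other hand, (\ref{eqn:rho}) gives $\kappa=x_0^2/4$ and $\pi x_0^2=2\sqrt{6e_{1/2}}$.
So $e_{1/2}=\pi^2/6$ and $\rho(x)=\sqrt{2-x^2}/\pi$. In particular, $\delta_i$ is the usual mean
spacing of the GUE.

Choose $i$ uniformly among the labels in $[N/4,3N/4]$, and put
$$
\mathcal L_j(s)=\delta_i^{-1}\{X_{i+j}(T/2+\tau_is)-X_i(T/2)\}.
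$$
As $Q$ is stationary, Theorem \ref{thm:main} shows that the gaps of $\mathcal L$ converge to $\Gamma^{1/2}$.
As $Q$ is reversible, an increment of $X_i$ is half the difference of a forward and a backward Brownian
increment \cite{LZ88}. So $\mathcal L_0$ is tight, and hence so is $\mathcal L$.

The law $Q$ is determinantal with the extended Hermite kernel. Its bulk scaling limit is
${\bf K}_{\sin}$ \cite{NF98,For10}. Choosing $i$ uniformly amounts to sampling a particle from the
one-point function. Thus the configurations $\sum_j\delta_{\mathcal L_j(s)}$, at any finite set of times,
converge to those of the extended sine process under its Palm measure.
Any limit of $\mathcal L$ consists of continuous curves with these configurations and with $\mathcal L_0(0)=0$.
The curves do not meet, by Theorem \ref{thm:repulsion}, and so they are determined by their configurations at
rational times. They are therefore the trajectories of the extended sine process, and their gaps have the law
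of $\Gamma^{1/2}$. \qed

\end{document}
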